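\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\begin{document}

\title[Power Savings for Periods of Hecke--Maass Forms]{Power Savings for Periods of Hecke--Maass Forms on Compact Locally Symmetric Spaces}
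\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact congruence locally symmetric space of any rank and $Y\subset X$ any smooth submanifold. We show that the period of a Hecke--Maass form along $Y$ is smaller than the local bound by a power of the spectral parameter, uniformly up to the walls of the Weyl chamber. For maximal flats on $SL(n,\R)$ this improves Harris's bound by a power for every $n$. We obtain a similar saving for restriction norms. The main step is a bound for the mass of a Hecke eigenfunction on a semialgebraic set, with an exponent independent of the degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bG$ be a connected semisimple group over $\Q$ which is adjoint and anisotropic, with $G=\bG(\R)$ noncompact. Let $K\subset G$ be maximal compact, let $K_f\subset\bG(\A_f)$ be open and compact, and put
\[
\mc X=\bG(\Q)\backslash\bG(\A)/K_f,\qquad X=\mc X/K .
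\]
We take $K_f$ small enough that $X$ is a manifold. It is a finite union of compact quotients of $G/K$. A \emph{Hecke eigenfunction} is an eigenfunction of the spherical Hecke algebras at all primes outside a fixed finite set. Write $\mf g=\mf k+\mf p$ for the Cartan decomposition, $\mf a\subset\mf p$ for a maximal abelian subspace and $W$ for the Weyl group. Let $(f_i)$ be an orthonormal basis of $L^2(X)$ consisting of Hecke--Maass forms, with spectral parameters $\nu_i\in\mf a^*_\C$. For a smooth submanifold $Y\subset X$ and $b\in C_c^\infty(Y)$, consider the \emph{periods}
\[
\mc P_i=\int_Y f_i(y)\,b(y)\,dy .
\]

A \emph{local bound} for $\mc P_i$ is one obtained by estimating the sum of $\abs{\mc P_j}^2$ over a spectral window and discarding all terms but one. Zelditch \cite{zelditch} obtained $\abs{\mc P_i}\ll\norm{\nu_i}^{(\dim X-\dim Y-1)/2}$ in this way, on any compact manifold. When $Y$ is a maximal flat, Michels \cite{michels} found the local bound for generic $\nu_i$. For $G/K=SL(n,\R)/SO(n)$, Harris \cite{harris} removed the genericity assumption by proving
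\begin{equation}\label{eq:harris}
\sum_{\norm{\Re\nu_j-\lambda}\le1}\abs{\mc P_j}^2\ll\tilde\beta(\lambda)(1+\norm\lambda)^{-n+1}L_n(\lambda),
\qquad \tilde\beta(\lambda)=\prod_{\alpha>0}(1+\abs{\ip\alpha\lambda}),
\end{equation}
for all $\lambda\in\mf a^*$, where $L_n(\lambda)\ll\log^n(2+\norm\lambda)$ is explicit.

Dynamical methods improve local bounds by a power of a logarithm \cite{sxz,cg2}. Improving them by a power is the analogue for periods of the subconvexity problem. For $Y$ a point this was done for many groups, starting with Iwaniec and Sarnak \cite{is}; see \cite{bm,marshallupper}. In rank one, Marshall \cite{marshallgeo} treated geodesics in surfaces and Hou \cite{hou} treated totally geodesic surfaces in $3$-manifolds. In higher rank, leaving aside periods that are tied to $L$-functions, the only power saving with $\dim Y>0$ that we know of is Marshall's bound \cite{marshallsl3} for the $L^2$ norm on a flat in $SL(3,\R)$ with $\nu_i$ regular.

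We obtain a power saving for every $X$, every $Y$ and every spectral parameter. Write $d_{ij}=\min_{w\in W}\norm{w\Re\nu_j-\Re\nu_i}$.

\begin{thm}\label{thm:main}
There is $\delta>0$, depending only on $X$, with the following property. For every smooth submanifold $Y$, every $b\in C_c^\infty(Y)$, every $N>0$ and all $i$,
\begin{equation}\label{eq:main}
\abs{\mc P_i}^2\ll_{b,N}T^{-\delta}\sum_j(1+d_{ij})^{-N}\abs{\mc P_j}^2+T^{-N},\qquad T=1+\norm{\nu_i}.
\end{equation}
The estimate also holds with $b$ replaced by $be^{i\phi}$, uniformly for real $\phi$ such that $\phi/T$ lies in a bounded subset of $C^\infty(Y)$.
\end{thm}

Thus every local bound improves by a power, whatever its shape. This applies to the bounds of Zelditch and Michels, and it gives the following.

\begin{cor}\label{cor:period}
Let $G/K=SL(n,\R)/SO(n)$ and let $Y$ be a maximal flat, closed or not. There is $\delta>0$ such that for all $i$,
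\[
\abs{\mc P_i}^2\ll\tilde\beta(\Re\nu_i)\,(1+\norm{\nu_i})^{-n+1-\delta}.
\]
\end{cor}

When $Y$ has small dimension, $b$ need not be smooth.

\begin{thm}\label{thm:restriction}
Let $Y_0\subset Y$ be compact. Suppose that more than $\dim Y$ positive roots $\alpha$, counted with multiplicity, satisfy $\abs{\ip\alpha{\Re\nu_i}}\ge T^{3/4}$. Then \eqref{eq:main} holds uniformly for $b\in L^1(Y_0)$, with $T^{-N}$ replaced by $T^{-N}\norm b_1^2$.
\end{thm}

By duality, this is a power saving over the local bound for $\norm{f_i}_{L^p(Y_0)}$, for every $p$. In rank one the hypothesis says that $Y$ has codimension at least $2$. For flats in $SL(n,\R)$ with $n\geq3$, it excludes only the $\nu_i$ that are close in direction to a permutation of $\pm(n-1,-1,\dots,-1)$. For example, Marshall's theorem extends to all $n$.

\begin{cor}\label{cor:restriction}
Let $G/K=SL(n,\R)/SO(n)$ with $n\ge4$, and let $Y_0$ be a compact part of a maximal flat. There is $\delta>0$ such that for $\Re\nu_i$ in a closed regular cone,
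\[
\norm{f_i}_{L^2(Y_0)}\ll(1+\norm{\nu_i})^{(n-1)(n-2)/4-\delta}.
\]
\end{cor}

We do not compute $\delta$, and we do not treat noncompact quotients.

\subsection{Outline of the proof}

Large periods force concentration in phase space along the flow-out of the conormal bundle \cite{cg1}. We use a version of this principle on the group, in the spirit of \cite{nv} and \cite{hh}. It reduces both theorems to the following statement, which involves no archimedean eigenvalue.

\begin{thm}\label{thm:mass}
Fix a compact set $\Omega\subset G$ and $z\in\bG(\A_f)$. There is $\delta_0>0$ such that for every $D$, every semialgebraic set $S\subset\Omega$ of complexity at most $D$ and every Hecke eigenfunction $\Phi\in L^2(\mc X)$,
\[
\int_S\abs{\Phi(gz)}^2\,dg\ll_D\vol(S)^{\delta_0}\norm\Phi^2 .
\]
\end{thm}

Estimates of this kind go back to \cite{bl,sv}. Marshall's method \cite{marshallupper} handles neighborhoods of subgroups that are ``weakly small''. Shem-Tov and Silberman \cite{ss1,ss2} introduced an induction on dimension to treat subvarieties with small stabilizers, and de Faveri and Shem-Tov \cite{dfst} overcame a large subgroup for certain lifts to hyperbolic $4$-manifolds.

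Theorem \ref{thm:mass} needs two further ingredients. The first deals with all subgroups at once: an eigenfunction on the building of $\bG(\Q_p)$ cannot concentrate on the building of a proper reductive subgroup (Lemma \ref{lem:building}). The proof lets $p\to\infty$ and ends by contradicting the fundamental parallelepiped inequality for unitary representations. The second makes $\delta_0$ independent of $D$, which allows $Y$ to be merely smooth. For this we apply the determinant method \cite{bp,pw} to the Hecke returns. Either there are few of them, or $S$ is nearly invariant under a larger rational subgroup, and we induct.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:restriction}}

\subsection{Preliminaries and Notation}

Fix an embedding $\bG\subset SL_M$ over $\Q$, and measure distances in $G$ with the Frobenius norm. Put $q=\dim G$. We write $g.Z$ for the adjoint action and identify $\mf g^*$ with $\mf g$ by the Killing form $\ip\cdot\cdot$. The norm on $\mf g$ is the Euclidean norm given by the Cartan involution.

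Choose finitely many $z_j\in\bG(\A_f)$, trivial at almost all primes, and a large ball $\Omega\subset G$, such that $\Omega\times\{z_j\}$ maps onto $\mc X$. For a Hecke eigenfunction $\Phi$ of norm $1$ put
\[
\mu(S)=\mu_\Phi(S)=\sum_j\int_{S\cap\Omega}\abs{\Phi(gz_j)}^2\,dg .
\]
Then $\mu(G)\ll1$, and Theorem \ref{thm:mass} amounts to $\mu(S)\ll_D\vol(S)^{\delta_0}$. All estimates are uniform in $\Phi$.

A set or function is \emph{tame} if it is semialgebraic, with arbitrary real coefficients, and its complexity is bounded in terms of $D$ and the fixed data. \emph{Implied constants may depend on $D$, but exponents may not.} We use the following standard facts.
\begin{itemize}
\item[(T1)] Tameness is preserved by first-order constructions, and tame choice functions exist. The frontier $\overline S-S$ has smaller dimension than $S$. A tame function is $C^2$ off a set of smaller dimension, and has $O(1)$ intervals of monotonicity on each line \cite{bcr}.
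\item[(T2)] The $\eta$-neighborhood in $G$ of a bounded tame set of dimension $m$ has volume $O(\eta^{q-m})$ \cite{yc}.
\item[(T3)] A tame set is a union of $O(1)$ tame cells. In suitable orthonormal coordinates, each is the graph of a $C^1$ map with derivative $O(1)$ over an open set. Any two points $x,y$ of a cell are joined within it by a path of length $O(\norm{x-y})$ \cite{kp}.
\item[(T4)] A tame subset of $[-1,1]^j$ of dimension at most $m$ is covered by the images of $O_k(1)$ maps $(0,1)^m\to\R^j$ whose derivatives up to order $k$ are at most $1$ (Yomdin--Gromov; see \cite{pw}).
\end{itemize}
A tame set $S\subset\Omega$ containing no ball of $G$ of radius $\theta$ lies within $O(\theta)$ of its boundary. So it has volume $O(\theta)$, and Theorem \ref{thm:mass} gives $\mu(S)\ll\theta^{\delta_0}$.

\subsection{Spectral Projection and Wave Packets}

Write $f=f_i$, $\nu=\nu_i$ and $\lambda=\Re\nu$. We may assume that $T$ is large. In Theorem \ref{thm:restriction} we take $\norm b_1=1$ and $\phi=0$.

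Let $h_0$ be a Paley--Wiener function on $\mf a^*_\C$ with $h_0(0)=1$, and put
\[
h(\nu')=1-\prod_{w\in W}\bigl(1-h_0(w\nu'-\nu)\bigr).
\]
Then $h(\nu)=1$. Since the imaginary parts of the $\nu_j$ are bounded, $h(\nu_j)\ll_N(1+d_{ij})^{-N}$. By the spherical Paley--Wiener theorem \cite[Ch.~IV]{helgason} there is a smooth bi-$K$-invariant function $k_\nu\ll T^{O(1)}$, supported in a fixed compact set, which acts on $f_j$ by $h(\nu_j)$. Let $\tilde Y\subset\mc X$ be the preimage of $Y$, and define $F\in C^\infty(X)$ by
\[
\ip uF=\int_Gk_\nu(g')\int_{\tilde Y}b(y)e^{i\phi(y)}u(yg')\,dy\,dg'\qquad(u\in C^\infty(\mc X)).
\]
Then $\mc P_i=\ip fF$ and $\norm F^2=\sum_j\abs{h(\nu_j)\mc P_j}^2$. Both theorems therefore follow from
\begin{equation}\label{eq:goal}
\abs{\ip fF}\ll_N T^{-\delta}\norm F+T^{-N}.
\end{equation}

Put $r=T^{-1/2}$ and $\kappa=T^{-1/3}$. Fix a real bump function $\vartheta$ supported in the unit ball of $\mf g$. For $\xi\in\mf g$ and $x\in\mc X$ let
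\[
\mc F_\xi u(x)=r^{-q/2}\int_{\mf g}u(xe^Z)\,\vartheta(Z/r)\,e^{-i\ip\xi Z}\,dZ .
\]
The operator $\mc F_\xi$ commutes with the Hecke operators. Plancherel's formula on $\mf g$ and the right invariance of the measure on $\mc X$ give, after normalizing $\vartheta$,
\begin{equation}\label{eq:plancherel}
\ip u{u'}=\int_{\mf g}\ip{\mc F_\xi u}{\mc F_\xi u'}\,d\xi .
\end{equation}

Only a fixed compact part of the preimage of $\supp b$ (or of $Y_0$) in $G\times\{z_j\}$ will matter. Cover it by finitely many sets $s([0,1]^a)K$, where $a=\dim Y$ and $s:[0,1]^a\to G$ is a smooth lift of a chart of $Y$. In such a chart put $\phi_0=\phi/T$.

\begin{lem}\label{lem:packets}
If $\dist(\xi,K.\lambda)\ge\kappa T$, then $\norm{\mc F_\xi f}\ll_N(T+\norm\xi)^{-N}$. Otherwise, choose $\xi_0\in T^{-1}K.\lambda$ with $\norm{\xi-T\xi_0}\le\kappa T$. In the setting of Theorem \ref{thm:main}, we then have $\mc F_\xi F(gz_j)\ll_NT^{-N}$ for $g\in\Omega$, unless there are a chart $s$, a point $u\in[0,1]^a$ and $k\in K$ with
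\begin{align}
g.\xi_0-s(u)k.\xi_0&=O(\kappa),\label{eq:c1}\\
\partial_l\phi_0(u)+\ip{g.\xi_0}{\partial_ls(u)\,s(u)^{-1}}&=O(\kappa)\qquad(1\le l\le a).\label{eq:c2}
\end{align}
In the setting of Theorem \ref{thm:restriction} the same holds with \eqref{eq:c2} omitted.
\end{lem}

\begin{proof}
Let $\mathsf a:G\to\mf a$ be the Iwasawa projection for the decomposition $NAK$, and $\rho$ the half sum of the positive roots. The matrix coefficient of $f$ is the spherical function, so by \cite[Ch.~IV, \S4]{helgason},
\[
\int_{\mc X}f(xg)\overline{f(xg')}\,dx=\varphi_\nu(g'^{-1}g)=\int_Ke^{(i\nu+\rho)\mathsf a(kg)}e^{(-i\nu+\rho)\mathsf a(kg')}\,dk .
\]
Hence $\norm{\mc F_\xi f}^2$ is bounded by the supremum over $k$ of an oscillatory integral over $\norm Z\le r$ with phase $\lambda(\mathsf a(ke^Z))-\ip\xi Z$. The gradient of this phase is $k^{-1}.\lambda-\xi+O(rT)$. After rescaling $Z$ by $r$, the gradient is $\gg r\dist(\xi,K.\lambda)\ge T^{1/6}$, while the higher derivatives are $O(r^2T)=O(1)$. Integration by parts proves the first claim.

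Next, $\overline{\mc F_\xi F(gz_j)}=\ip\psi F$, where $\psi(ge^Zz_j)$ is $e^{i\ip\xi Z}$ times an amplitude that is smooth at scale $r$ and supported in $\norm Z\le r$. Insert $\psi$ in the definition of $F$ and fix $g'$. We obtain integrals over sets of $y=s(u)k$ of diameter $O(r)$, with phase $\phi(u)+\ip\xi{\log(g^{-1}yg')}$. Up to $O(rT)$, its derivatives are $\ip{g.\xi}{y.U}$ in the direction $U\in\mf k$, and $\partial_l\phi+\ip{g.\xi}{\partial_ls\,s^{-1}}$ in the direction $u_l$. As before, the integral is negligible unless all of these are $O(\kappa T)$ at some point. This gives \eqref{eq:c2}, together with
\[
\dist(s(u)^{-1}g.\xi_0,\mf p)\ll\kappa .
\]
In Theorem \ref{thm:restriction} we integrate by parts over $K$ only, and obtain just the last condition.

Write $s(u)^{-1}g=ke^Z$ with $k\in K$ and $Z\in\mf p$ bounded. The $\mf k$-component of $e^Z.\xi_0$ is $\sinh(\ad Z)\xi_0$. Since $\ad Z$ is symmetric and bounded, $\norm{e^Z.\xi_0-\xi_0}\ll\norm{\sinh(\ad Z)\xi_0}\ll\kappa$. This is \eqref{eq:c1}.
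\end{proof}

\subsection{The Exceptional Set}

Let $S_\xi\subset\Omega$ be the set of $g$ for which the conditions of Lemma \ref{lem:packets} can be solved.

\begin{lem}\label{lem:thin}
For every Hecke eigenfunction $\Phi$ of norm $1$ we have $\mu_\Phi(S_\xi)\ll T^{-\delta_0/13}$.
\end{lem}

\begin{proof}
Cut $[0,1]^a$ into $O(T^{a/D})$ cubes of side about $T^{-1/D}$. On each cube, replace $\phi_0$ by its Taylor polynomial of degree $D$. Replace $s$ by its Taylor polynomial composed with the nearest point retraction onto $G$. The errors are $O(T^{-1})$ in $C^1$. So $S_\xi$ is covered by $O(T^{a/D})$ tame sets, each defined by conditions of the same form with $s$ and $\phi_0$ tame. We claim that if such a set contains a ball of radius $\theta\le1$, then $\theta\ll T^{-1/12}$. Theorem \ref{thm:mass} then gives $\mu_\Phi(S_\xi)\ll T^{a/D-\delta_0/12}$, and we take $D$ large.

Choose $u$ and $k$ as tame functions of $g$ on the ball, and put $y=s(u)k$. The functions $u$ and $y$ are $O(1)$, and $E=y.\xi_0-g.\xi_0$ is $O(\kappa)$. When \eqref{eq:c2} is imposed, we also have
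\[
a_l:=\partial_l\phi_0(u)+\ip{y.\xi_0}{\partial_ls(u)\,s(u)^{-1}}=O(\kappa).
\]
By piecewise monotonicity on lines in a semialgebraic chart, the gradient of a tame function bounded by $B$ has mean $O(B/\theta)$ on the ball. So there is a point near which $u$ and $k$ are $C^2$, and at which
\[
du,\ dy=O(1/\theta),\qquad dE,\ da_l=O(\kappa/\theta).
\]
For a unit vector $Z\in\mf g$, let $Z'y$ be the image of the tangent vector $Zg$ under $dy$. Then $Z'=O(1/\theta)$, and the bounds on $E$ and $dE$ give
\begin{equation}\label{eq:tangent}
[Z'-Z,\,y.\xi_0]=O(\kappa/\theta).
\end{equation}

Suppose that \eqref{eq:c2} holds. Since $\xi_0\perp\mf k$, the $1$-form $\omega=\ip{\xi_0}{y^{-1}dy}$ equals $\sum a_l\,du_l-d(\phi_0\circ u)$. Hence $d\omega=\sum da_l\wedge du_l=O(\kappa\theta^{-2})$. On the other hand, the Maurer--Cartan equation and \eqref{eq:tangent} give
\[
-d\omega(Z_1g,Z_2g)=\ip{y.\xi_0}{[Z_1',Z_2']}=\ip{y.\xi_0}{[Z_1,Z_2]}+O(\kappa\theta^{-2}).
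\]
As $[\mf g,\mf g]=\mf g$ and $\norm{y.\xi_0}\asymp1$, we get $\theta\ll\kappa^{1/2}=T^{-1/6}$.

In the setting of Theorem \ref{thm:restriction}, the vectors $y^{-1}.Z'$ lie in $\mf k+\mf t$ for a subspace $\mf t\subset\mf p$ of dimension at most $a$. Conjugate \eqref{eq:tangent} by $y^{-1}$ and take $\mf k$-components. This shows that $\ad\xi_0:\mf p\to\mf k$ maps the unit ball to within $O(\kappa/\theta)$ of $[\xi_0,\mf t]$. So at most $a$ of its singular values exceed $O(\kappa/\theta)$. These singular values include the numbers $\abs{\ip\alpha\lambda}/T$, with multiplicity, and more than $a$ of those are at least $T^{-1/4}$. Hence $\theta\ll\kappa T^{1/4}=T^{-1/12}$.
\end{proof}

Now apply \eqref{eq:plancherel} to $\ip fF$. By Lemma \ref{lem:packets}, the $\xi$ far from $K.\lambda$ contribute $O(T^{-N}\norm F)$. For the other $\xi$, the function $\mc F_\xi f$ is a Hecke eigenfunction, so Lemmas \ref{lem:packets} and \ref{lem:thin} give
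\[
\abs{\ip{\mc F_\xi f}{\mc F_\xi F}}\ll T^{-\delta_0/26}\norm{\mc F_\xi f}\,\norm{\mc F_\xi F}+T^{-N}.
\]
Integrating over $\xi$ and using Cauchy--Schwarz and \eqref{eq:plancherel} proves \eqref{eq:goal}.

\subsection{The Corollaries}

Pass to a finite cover of each component of $X$, so that the lattice comes from $SL(n,\R)$. The right side of \eqref{eq:harris}, with $L_n$ replaced by $(1+\norm\lambda)^\epsilon$, changes by a factor $(1+d)^{O(1)}$ when $\lambda$ moves a distance $d$. So the sum in \eqref{eq:main} is $O(\tilde\beta(\Re\nu_i)T^{-n+1+\epsilon})$, and Corollary \ref{cor:period} follows.

For Corollary \ref{cor:restriction}, we may take $Y_0$ of small diameter. For $\lambda$ in a closed regular cone and $H\in\mf a$ bounded, Marshall \cite{marshalllp} proved $\varphi_\lambda(e^H)\ll\prod_{\alpha>0}(1+\norm\lambda\abs{\alpha(H)})^{-1/2}$. The pre-trace inequality of \cite[\S2.2]{harris} and Young's inequality then give, for $\norm\lambda\asymp T$,
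\[
\sum_{\norm{\Re\nu_j-\lambda}\le1}\abs{\mc P_j}^2\ll\norm b_2^2\,T^{n(n-1)/2}\int_{\norm H\le1}\prod_{\alpha>0}(1+T\abs{\alpha(H)})^{-1/2}\,dH .
\]
By Mehta's integral, $\prod\abs{\alpha(H)}^{-t}$ is locally integrable for $t<2/n$. As $2/n\le1/2$, the last integral is $O(T^{-n+1+\epsilon})$. Terms of \eqref{eq:main} with $d_{ij}\gg T$ are negligible. Theorem \ref{thm:restriction} and duality finish the proof.

\section{The mass of a semialgebraic set}

This section proves Theorem \ref{thm:mass}, using lemmas from Sections \ref{sec:building} and \ref{sec:lemmas}. Representations $V$ of $\bG$ are defined over $\Q$, are written as right actions, and come with a fixed lattice $V(\Z)$. The letters $C$ and $c$ denote large and small positive exponents. They may depend on $V$ but not on $D$, and $C$ may change from line to line.

\subsection{Preliminaries}

A rational vector has \emph{height} at most $H$ if it equals $x/m$, where $m$ and the entries of $x$ are integers bounded by $H$. We always take $H\ge2$. A variety has \emph{size} $(d,H)$ if it is the zero set of at most $d$ polynomials of degree at most $d$, with integer coefficients bounded by $H$. We use three facts.
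\begin{itemize}
\item[(H1)] If we start from varieties of size $(d,H)$, then their $\Q$-irreducible components, singular loci, intersections, products and closures of images under fixed polynomial maps have size $(d',H^{d'})$, with $d'$ independent of $H$. This is effective elimination theory; see \cite{kps}.
\item[(H2)] A fixed semialgebraic function defined over $\Q$ that is positive at a rational point of height at most $H$ is at least $H^{-C}$ there. Indeed, by quantifier elimination its value is a root of a nonzero integer polynomial with coefficients $H^{O(1)}$.
\item[(H3)] Let $w\in V(\Q)$ have height at most $H$ and stabilizer $\bL_w$. Balls in $\bL_w(\R)$ about $1$ of radius at most $H^{-C}$ are connected. For $g$ in a fixed bounded set, the map $x\mapsto wx$ has an $H^C$-Lipschitz section on $wG\cap B(wg,H^{-C})$ that sends $wg$ to $g$.
\end{itemize}
To prove (H3), take $g=1$ and send $u$ to the point of $\{x:wx=u\}$ nearest to $1$. For small $t>0$ this is a $t^{-1}$-Lipschitz section on $wG\cap B(w,t)$, and balls in $\bL_w(\R)$ of radius at most $t$ are connected. The supremum of such $t\le1$ is a positive semialgebraic function of $w$ defined over $\Q$. Apply (H2) and translate by $g$.

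\subsection{Amplification Relative to a Subgroup}

\begin{lem}\label{lem:amplify}
Let $v\in V(\Z)$ have connected stabilizer $\bL\ne\bG$, and let $S\subset\bL(\R)\Omega$ be a left $\bL(\R)$-invariant Borel set. For $P\ge\max(2,\norm v)$,
\[
\mu(S)\ll\frac{\log P}{P}\int\#\{w\in v\bG(\Q):\ w\text{ has height at most }P^C,\ wg\in vS\}\,d\mu(g).
\]
\end{lem}

\begin{proof}
We may assume that $P$ is large. For a compact right $K_f$-invariant set $B\subset\bG(\A_f)$, put
\[
I(B)=\int_{\bL(\Q)\backslash(S\times\bL(\A_f)B)}\abs\Phi^2=\int_{\mc X}\abs{\Phi(x)}^2\,n_B(x)\,dx ,
\]
where $n_B(x)$ counts the $\gamma\in\bL(\Q)\backslash\bG(\Q)$ with $\gamma x\in S\times\bL(\A_f)B$. Let $B_0=\bigcup z_jK_f$. Taking $\gamma=1$ shows that $\mu(S)\ll I(B_0)$.

Consider the primes $p\in[P,2P]$ for which $\bG$ is split over $\Z_p$ and $\bL$ extends to a closed reductive subgroup scheme over $\Z_p$. By Chebotarev's theorem and Lemma \ref{lem:subgroups}(c), there are $\gg P/\log P$ of them. For each one, $B_0=B_0^p\times K_p$ with $K_p=\bG(\Z_p)$. In the notation of Lemma \ref{lem:building}, put $B^{(p)}=B_0^p\times(B_p(R)-L_pK_p)$. Apply that lemma with
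\[
\mc W=L^2\bigl(\bL(\Q)\backslash(S\times\bL(\A_f^p)B_0^p\times L_p)\bigr),\qquad\phi(g)(y,l)=\Phi(y,lg).
\]
Here $L_p$ acts by right translation, and $\phi(g)\in\mc W$ because $\bL(\Q)\backslash\bL(\A)$ is compact. We obtain $I(B_0)\ll I(B^{(p)})$. The constants are uniform in $\bL$ by Lemma \ref{lem:subgroups}(a).

The sets $\bL(\A_f)B^{(p)}$ are pairwise disjoint, since an element of one of them lies outside $L_{p'}K_{p'}$ at $p'=p$ and at no other of our primes. Summing over $p$ gives
\[
I(B_0)\ll\frac{\log P}P\,I(B),\qquad B=\bigcup_pB^{(p)}.
\]
Finally, a coset $\gamma$ counted by $n_B(gz_j)$ is determined by $w=v\gamma$. This vector satisfies $wg\in vS$, so its norm is $O(P)$. It lies in $vB^{(p)}z_j^{-1}$ for some $p$, so its denominator is at most $P^C$.
\end{proof}

\subsection{Inductive Step}

\begin{lem}\label{lem:induction}
Let $0\le e\le m<q$ and fix $V$. There is $\delta>0$ with the following property. If $v\in V(\Z)$ has connected stabilizer $\bL$ of dimension $m-e$, and $\Sigma\subset vG$ is tame of dimension at most $e$, then
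\[
\mu\{g:\dist(vg,\Sigma)\le\eta\}\ll(2+\norm v)\,\eta^\delta\qquad(\eta>0).
\]
\end{lem}

Take $V$ to be the space of $M\times M$ matrices, $v=1$ and $e=m=q-1$. A tame set $S\subset\Omega$ lies within $O(\vol(S)^{1/q})$ of its boundary, so Theorem \ref{thm:mass} follows.

\begin{proof}
We induct on $(m,e)$ in lexicographic order, for all $V$ at once. A set of negative dimension is empty, so no separate base case is needed. We may assume that $\eta$ is small and that $\Sigma$ is one of the cells in (T3). Put $P=\eta^{-c}$, where $c$ will be chosen last. We may assume $\norm v\le P$, since otherwise the claim is trivial for $\delta\le c$.

\emph{Step 1: counting returns.} Apply Lemma \ref{lem:amplify} to $S=\{g\in\bL(\R)\Omega:\dist(vg,\Sigma)\le\eta\}$, and let $H=P^C$ be the height bound there. We must count rational points of height at most $H$ in the tame set $vSg^{-1}$. Use Lemma \ref{lem:counting} with $H^\epsilon=P^{1/2}$. All but $O(P^{1/2})$ of these points $w$ are smooth points of a $\Q$-irreducible variety $\mc U$, of positive dimension and size $(d,H^d)$, such that $g$ lies in
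\[
\mc Z(w,\mc U)=\{g\in\Omega:\ (\mc U(\R)\cap B(w,H^{-d}))\,g\subset vS\}.
\]
Here $d$ is independent of $D$ and $c$. There are at most $H^C$ pairs $(w,\mc U)$, so
\[
\mu(S)\ll P^{-1/2}\log P+H^C\max\mu(\mc Z(w,\mc U)).
\]
It is therefore enough to prove
\begin{equation}\label{eq:Z}
\mu(\mc Z(w,\mc U))\ll H^C\eta^{c'}
\end{equation}
for all small $c$, with $C$ and $c'>0$ independent of $c$. Fix a pair with $w\in v\bG(\Q)$ and $\mc Z=\mc Z(w,\mc U)$ nonempty.

\emph{Step 2: a larger subgroup.} Since $w$ is a smooth rational point, $\mc U$ is geometrically irreducible and its real points near $w$ are Zariski dense. These points lie in $wG$, so $\mc U$ lies in the closure of $w\bG$. The orbit map is smooth with connected fibers. Hence $\mc C=\{x\in\bG:wx\in\mc U\}$ is geometrically irreducible, is smooth at $1$, and has dimension greater than $\dim\bL$.

The Zariski closures of the product sets $\mc C^k$ form an increasing chain of irreducible varieties, which is stationary from $k=q$ on. Its last term is a closed submonoid, hence a connected $\Q$-subgroup $\bL'$. Put $e'=m-\dim\bL'$, so that $e'<e$. By (H1) and Lemma \ref{lem:subgroups}(b), $\bL'$ is the stabilizer of some $v'\in V'(\Z)$ with $\norm{v'}\le H^C$, where $V'$ depends only on $V$ and $d$.

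Write $\mc C_t=\mc C(\R)\cap B(1,t)$. Let $\zeta\asymp\eta^{c_1}$ be the reciprocal of an integer, with $c_1$ small and $c$ much smaller than $c_1$. The semialgebraic set $\mc C_\zeta^q$ is Zariski dense in $\bL'$, so it has nonempty interior in $\bL'(\R)$. By (H2), it contains a ball of $\bL'(\R)$ of radius $r=(\zeta/H)^C$.

\emph{Step 3: approximate invariance.} The tame set $A=\{g\in G:wg\in\Sigma\}$ has dimension at most $m$. Take $\theta=H^{-C}$ and $\eta_1=H^C\eta$, and let
\[
A'=\{a\in A:\ \dist(a,\Omega)\le1,\ \dist(xa,A)\le\eta_1\text{ for all }x\in\mc C_\theta\}.
\]
If $g\in\mc Z$ and $x\in\mc C_\theta$, then $\dist(wxg,\Sigma)\le\eta$, so $xg$ is within $H^C\eta$ of $A$ by (H3). This includes $x=1$. Enlarging $\eta_1$, we conclude that $\mc Z$ lies within $\eta_1$ of $A'$.

Let $\partial$ be the boundary of $A'$ relative to $A$. It is tame of dimension less than $m$. Let $A''$ be the set of points of $A'$ at distance more than $H^C\zeta$ from $\partial$, with $C$ large. We claim that if $a\in A''$, and $a_1\in A$ is within $O(\zeta)$ of $a$, then $a_1\in A'$.

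Indeed, by (T3), $wa$ and $wa_1$ are joined in $\Sigma$ by a path of length $O(H\zeta)$. By (H3), this lifts to a path in $A$ from $a$ to a point $a_2$ with $wa_2=wa_1$. Then $a_1a_2^{-1}$ is an element of $\bL_w(\R)$ close to $1$. By (H3) again, $a_2$ is joined to $a_1$ by a short path in $\bL_w(\R)a_2\subset A$. The whole path stays within $H^C\zeta$ of $a$, so it misses $\partial$. This proves the claim.

We have $\eta_1\le\zeta\le\theta$. Applying the claim and the definition of $A'$ alternately, $q$ times, gives
\begin{equation}\label{eq:invariant}
\dist(xa,A)\ll\eta_1\qquad(a\in A'',\ x\in\mc C_\zeta^q).
\end{equation}

\emph{Step 4: passing to the quotient.} Choose a maximal family $a_1,\dots,a_J\in A''$ such that the vectors $v'a_j$ are $H^C\eta_1$-separated. Since $\mc C_\zeta^q$ fixes $v'$, the $\eta_1$-neighborhoods in $G$ of the sets $\mc C_\zeta^qa_j$ are disjoint. Each has volume $\gg r^q\eta_1^{q-\dim\bL'}$. By \eqref{eq:invariant} and (T2), their union has volume $O(\eta_1^{q-m})$. Hence $J\ll r^{-q}\eta_1^{-e'}$, and so
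\[
J\,(H^C\eta_1)^{e'+1}\ll H^Cr^{-q}\eta\le\eta^{1/2}
\]
when $e'\ge0$, provided that $c_1$ and $c$ are small. If $e'<0$, the same bound for $J$ gives $J=0$, so $A''$ is empty. If $e'\ge0$, Lemma \ref{lem:covering} shows that $v'A''$ lies within $O(\eta^{1/2q})$ of a tame set $\Sigma'\subset v'\overline{A''}$ of dimension at most $e'$. Therefore
\[
\mc Z\subset\{g:\dist(g,\partial)\le H^C\zeta\}\cup\{g:\dist(v'g,\Sigma')\ll H^C\eta^{1/2q}\}.
\]
The first set is covered by the case $(m-1,m-1)$ of the lemma and the second by the case $(m,e')$. This proves \eqref{eq:Z}.
\end{proof}

\section{Eigenfunctions on the building}\label{sec:building}

Let $\bG$ be split over $\Z_p$, and let $\bL\ne\bG$ be a closed reductive subgroup scheme over $\Z_p$ with connected fibers. Write $G_p$ and $L_p$ for the groups of $\Q_p$-points, and $K_p=\bG(\Z_p)$. Give $K_p$ and $K_p\cap L_p$ volume $1$. A maximal split torus of $\bL$ lies in a split maximal torus of $\bG$. Let $\Lambda_L\subset\Lambda$ be their cocharacter lattices, and note that $\Lambda/\Lambda_L$ is torsion free. In this section $W$ is the Weyl group of $\Lambda$, and $W_L$ is the relative Weyl group of $L_p$.

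For $\lambda\in\Lambda$ put $\rho_G(\lambda)=\frac14\sum\abs{\alpha(\lambda)}$, summed over all roots. Define $\rho_L$ on $\Lambda_L$ in the same way, counting multiplicities. Let
\[
\tau_\lambda=p^{-\rho_G(\lambda)}\mathbf 1_{K_p\lambda(p)K_p},\qquad B_p(R)=\bigcup_{\rho_G(\lambda)\le R}K_p\lambda(p)K_p ,
\]
and define $\tau^L_\lambda$ similarly. We write $\widehat\tau(\chi)$ for the Satake transform of $\tau$ at a character $\chi:\Lambda\to\C^\times$. We call $\chi$ \emph{Hermitian} if $\bar\chi^{-1}\in W\chi$. The parameter of a Hecke eigenfunction in $L^2(\mc X)$ is Hermitian.

\begin{lem}\label{lem:building}
There are $R$ and $p_0$, depending only on $\bG$ and the geometric conjugacy class of $\bL$, such that the following holds for $p\ge p_0$. Let $\mc W$ be a separable unitary representation of $L_p$. Suppose that $\phi:G_p/K_p\to\mc W$ satisfies $\phi(lg)=l\phi(g)$ for $l\in L_p$ and is a Hecke eigenfunction with Hermitian parameter $\chi$. Then, with a constant depending on the same data,
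\[
\norm{\phi(1)}^2\ll\int_{L_p\backslash(L_pB_p(R)-L_pK_p)}\norm{\phi(g)}^2\,dg .
\]
\end{lem}

\subsection{Preliminaries}

There are only finitely many possibilities, up to $W$, for $\Lambda_L\subset\Lambda$ and the relative root data of $L_p$. This is because Frobenius acts on a maximal torus of $\bL$ through an element of the Weyl group of $\bG$. Fix one possibility and fix positive systems. Write $\Lambda^+$ and $\Lambda_L^+$ for the dominant cones.

We need the following consequence of Macdonald's formula \cite{macdonald,casselman}. For $\lambda\in\Lambda_L^+$, the transform $\widehat\tau^L_\lambda$ is a combination of the $e^{\lambda'}$ with $\lambda'\in\conv(W_L\lambda)$. As $p\to\infty$, its coefficients converge to those of the Weyl character $s_\lambda$ of a reduced root system in $\Lambda_L$ with Weyl group $W_L$. This is the coroot system if $L_p$ is split. The same holds for $G_p$.

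Call a character $\chi$ \emph{dominant} if $\abs{\chi(a)}\ge1$ for the simple roots $a$ of this system. Suppose that $p\to\infty$ along a sequence, with dominant characters $\chi$ such that $\chi(-a)\to x_a$ for each simple $a$. Then for dominant $\lambda$,
\begin{equation}\label{eq:Q}
\widehat\tau_\lambda(\chi)/\chi(\lambda)\to Q_\lambda(x),
\end{equation}
where $Q_\lambda$ is $e^{-\lambda}s_\lambda$, viewed as a polynomial in the $e^{-a}$. Let $J=\{a:x_a\ne0\}$ and let $\check\rho$ be the half sum of the positive roots of the system. Weyl's formula gives
\[
Q_\lambda(x)=\sum_{w\in W_J}\operatorname{sgn}(w)\,x^{\lambda+\check\rho-w(\lambda+\check\rho)}\Big/\sum_{w\in W_J}\operatorname{sgn}(w)\,x^{\check\rho-w\check\rho},
\]
interpreted by continuity. This extends $\lambda\mapsto Q_\lambda(x)$ to the whole lattice as an \emph{exponential polynomial}, meaning a finite sum of polynomials times characters with values in $\C^\times$. We note three properties.
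\begin{itemize}
\item $Q_\lambda(x)=1$ if $W_J$ fixes $\lambda$. In particular $Q_0(x)=1$.
\item $Q_\lambda(x)=0$ if a reflection in $W_J$ fixes $\lambda+\check\rho$.
\item An exponential polynomial is determined by its values on the dominant cone. On $\Z$, it is determined by its values at the positive integers.
\end{itemize}

\subsection{Proof of Lemma \ref{lem:building}}

By a direct integral decomposition we may assume that $\mc W=\sigma$ is irreducible and that $u=\phi(1)$ is a unit vector. Then $\sigma$ is spherical. Let $\chi_\sigma$ be its dominant Satake parameter, and take $\chi$ dominant too. If the lemma fails, there is a sequence of such data with $p\to\infty$ and $R\to\infty$ along which the integral tends to $0$. We pass to a subsequence along which the root data are constant and the countably many bounded quantities below converge.

Let $F\in\operatorname{Ind}_{L_p}^{G_p}\sigma$ be the restriction of $\phi$ to $L_pK_p$. It has norm $1$. For a Hecke operator $\tau$, put
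\[
\mc E(\tau)=\ip{\tau F}F=\int_{L_p}\tau(l)\ip{\sigma(l)u}u\,dl .
\]
As $\chi$ is Hermitian, $\ip{\tau F}\phi=\widehat\tau(\chi)$. So $\widehat\tau(\chi)-\mc E(\tau)=\ip{\tau F}{\phi-F}$, and Cauchy--Schwarz gives, for each fixed $\lambda$,
\begin{equation}\label{eq:atom}
\mc E(\tau_\lambda)=\widehat\tau_\lambda(\chi)+o\bigl(\mc E(\tau_\lambda^**\tau_\lambda)^{1/2}\bigr).
\end{equation}
Let $x$ and $y$ be the limits attached to $\chi_\sigma$ and $\chi$ as in \eqref{eq:Q}. The Cartan decompositions of $G_p$ and $L_p$ give
\begin{equation}\label{eq:E}
\mc E(\tau_\lambda)=\sum_{\lambda'\in W\lambda\cap\Lambda_L^+}\psi(\lambda')\bigl(Q^L_{\lambda'}(x)+o(1)\bigr),
\qquad\psi(\lambda')=p^{\rho_L(\lambda')-\rho_G(\lambda')}\chi_\sigma(\lambda').
\end{equation}

\emph{Step 1: comparing growth rates.} For $t\ge0$ put
\[
\norm\lambda_t=\max_{w\in W}\log\abs{\chi(w\lambda)}+t\rho_G(\lambda).
\]
This is a $W$-invariant seminorm, since $\chi$ is Hermitian. Let $t\ge0$ be minimal such that $\log\abs{\psi(\lambda')}\le\norm{\lambda'}_t$ on $\Lambda_L^+$. Both sides are linear on the intersection of $\Lambda_L^+$ with each Weyl chamber of $\bG$. So either $t=0$, or equality holds at one of a fixed finite set of nonzero vectors.

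By \eqref{eq:E}, $\mc E(\tau_\lambda)\ll_\lambda e^{\norm\lambda_t}$. The Satake transform is unitriangular with bounded coefficients. Hence $\tau_\lambda^**\tau_\lambda$ is a combination, with bounded coefficients, of the $\tau_{\lambda'}$ with $\lambda'\in\conv(W\lambda)-\conv(W\lambda)$. These satisfy $\norm{\lambda'}_t\le2\norm\lambda_t$. So the error term in \eqref{eq:atom} is $o(e^{\norm\lambda_t})$.

Put $a_{\lambda'}=\lim\psi(\lambda')e^{-\norm{\lambda'}_t}$ and $b_\lambda=\lim\chi(\lambda)e^{-\norm\lambda_t}$. Applying \eqref{eq:atom} and \eqref{eq:E} to $j\lambda$ gives
\begin{equation}\label{eq:limit}
\sum_{\lambda'\in W\lambda\cap\Lambda_L^+}a_{\lambda'}^j\,Q^L_{j\lambda'}(x)=b_\lambda^j\,Q_{j\lambda}(y)\qquad(\lambda\in\Lambda^+,\ j\ge1).
\end{equation}
Discard the terms with $a_{\lambda'}=0$ or $b_\lambda=0$. What remains is an identity of exponential polynomials in $j$, so it also holds at $j=0$. Thus the number of $\lambda'\in W\lambda\cap\Lambda_L^+$ with $a_{\lambda'}\ne0$ is $1$ if $b_\lambda\ne0$, and is $0$ otherwise.

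If $t\to\infty$, then $b_\lambda=0$ for all $\lambda\ne0$, while $\abs{a_{\lambda'}}=1$ for some $\lambda'\ne0$. This is impossible. So we may assume that $t$ is bounded. Then every $b_\lambda$ is nonzero, and \emph{every $W$-orbit in $\Lambda$ contains exactly one $\lambda'\in\Lambda_L^+$ with $a_{\lambda'}\ne0$.}

\emph{Step 2: matching parameters.} In particular $\Lambda=\bigcup_ww\Lambda_L$. So $\Lambda_L=\Lambda$, and $\bL$ is split of full rank. Choose a regular $\lambda_1\in\Lambda_L^+$ with $a_{\lambda_1}\ne0$. Change the positive system of $\bG$ so that $\lambda_1$ is dominant, and conjugate $\chi$ accordingly. Now $\Lambda^+\subset\Lambda_L^+$. Regard $\rho_L$ and $\rho_G$ as the linear forms that they define on $\Lambda^+$, so that $\psi$ is a character of $\Lambda$.

Since $\bG$ is adjoint, the fundamental coweights $\varpi_\alpha$ form a basis of $\Lambda$. The ratio $\psi/\chi$ is bounded above at each $\varpi_\alpha$ and bounded below at $\lambda_1$. So it converges to a character $\omega:\Lambda\to\C^\times$. For dominant $\lambda$, the one nonzero term on the left of \eqref{eq:limit} is therefore $\lambda'=\lambda$. Hence
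\begin{equation}\label{eq:match}
\omega(\lambda)\,Q^L_\lambda(x)=Q_\lambda(y)
\end{equation}
for all $\lambda\in\Lambda^+$, and so for all $\lambda\in\Lambda$. Also, for each simple root $\beta$ of $\bL$,
\begin{equation}\label{eq:size}
\abs{\chi_\sigma(\beta^\vee)}\asymp p^{\rho_G(\beta^\vee)-1}\abs{\chi(\beta^\vee)} .
\end{equation}
Here $\rho_G(\beta^\vee)\ge2$ unless $\beta$ is simple for $\bG$. So $x_{\beta^\vee}\ne0$ only if $\beta$ is simple for $\bG$.

Let $\alpha$ be a simple root of $\bG$ that is not a root of $\bL$, and take $\lambda=-\varpi_\alpha$. Then $\beta(\lambda)=0$ whenever $x_{\beta^\vee}\ne0$, so $Q^L_\lambda(x)=1$. By \eqref{eq:match}, $Q_\lambda(y)\ne0$. But the reflection in $\alpha$ fixes $\lambda+\check\rho$. Hence $y_{\alpha^\vee}=0$, that is, $\abs{\chi(\alpha^\vee)}\to\infty$.

\emph{Step 3: unitarity.} Suppose that some simple root $\beta$ of $\bL$ is not simple for $\bG$. Its expansion in simple roots of $\bG$ involves an $\alpha$ that is not a root of $\bL$, since otherwise $\beta$ would be a sum of several positive roots of $\bL$. Then $\abs{\chi(\beta^\vee)}\ge\abs{\chi(\alpha^\vee)}\to\infty$. By \eqref{eq:size}, $\abs{\chi_\sigma(\beta^\vee)}/p\to\infty$, contradicting Lemma \ref{lem:fpp}.

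So every simple root of $\bL$ is simple for $\bG$. As $\bL\ne\bG$, some $\varpi_\alpha$ is central in $\bL$. The central character of $\sigma$ is unitary, so $\abs{\psi(\varpi_\alpha)}=p^{-\rho_G(\varpi_\alpha)}\to0$. But $\abs{\chi(\varpi_\alpha)}\ge1$, and this contradicts $\omega(\varpi_\alpha)\ne0$. \qed

\section{Lemmas}\label{sec:lemmas}

The first lemma is a variant of the Pila--Wilkie theorem \cite{pw}, proved by the same method; compare also \cite{habegger}. The point is that $d$ does not depend on the complexity of $E$.

\begin{lem}\label{lem:counting}
Given $M$ and $\epsilon>0$, there is $d$ with the following property. Let $E\subset\R^M$ be tame and $H\geq 2$. Then all but $O(H^\epsilon)$ of the rational points $w\in E$ of height at most $H$ are smooth points of a $\Q$-irreducible variety $\mc U$, of positive dimension and size $(d,H^d)$, with $\mc U(\R)\cap B(w,H^{-d})\subset E$.
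\end{lem}

\begin{proof}
We prove the statement for the points on a variety $\mc U$ of dimension at most $j$ and size $(d_0,H^{d_0})$, by induction on $j$, allowing $d$ to depend on $d_0$. The case $j=0$ is trivial. We may assume that $H$ is large. By (H1) and induction, we may assume that $\mc U$ is $\Q$-irreducible of dimension $j$, and consider only its smooth points.

Suppose that $\mc U(\R)\cap B(w,H^{-d})\not\subset E$. For large $d$ this set is connected, by (H2). So $w$ is within $H^{-d}$ of the boundary of $E\cap\mc U(\R)$ in $\mc U(\R)$, which is tame of dimension less than $j$. Project to $j$ coordinates that are algebraically independent on $\mc U$, and divide by $\lceil2H\rceil$. We obtain rational points with denominator at most $H^3$, lying within $H^{-d}$ of a tame subset of $[-1,1]^j$ of dimension less than $j$. We claim that they lie on $O(H^{\epsilon/2})$ hypersurfaces of size $(d_1,H^{d_1})$, with $d_1$ depending only on $j$ and $\epsilon$. Each of these cuts $\mc U$ in smaller dimension, so the lemma then follows by induction with $\epsilon/2$ in place of $\epsilon$.

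The claim is clear for $j=1$, so let $j\ge2$. Let $J\asymp a^j$ be the number of monomials of degree at most $a$ in $j$ variables. Parametrize the tame set by (T4), with $k$ large in terms of $a$, and cut each domain $(0,1)^{j-1}$ into cubes of side $t$. Take $J$ of our points near the image of one cube, and form the determinant of the values of the monomials at these points. The Taylor expansion estimate of \cite{bp,pw} bounds it by $O_a(t^B+H^{-d})$, where $B\asymp J^{j/(j-1)}$. If the determinant is nonzero, it is at least $H^{-3aJ}$.

Take $d>3aJ$, and take $t$ to be a small multiple of $H^{-3aJ/B}$. Then all these determinants vanish. So the points attached to one cube lie on a hypersurface of degree at most $a$, whose coefficients are $H^{O_a(1)}$ by Cramer's rule. Since $aJ/B\asymp a^{-1/(j-1)}$, the number of cubes is $O(H^{\epsilon/2})$ for large $a$.
\end{proof}

\begin{lem}\label{lem:covering}
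Let $S$ be a tame set covered by $J$ balls of radius $\epsilon$, and let $e\ge0$. Then $S$ lies within $O((J\epsilon^{e+1})^{1/(e+1)})$ of a tame subset of $\overline S$ of dimension at most $e$.
\end{lem}

\begin{proof}
Consider a cell of $S$ as in (T3), which is a graph over an open set $U\subset\R^j$ with $j>e$. The projection of $U$ to $\R^{e+1}$ has volume $O(J\epsilon^{e+1})$. So every point of $U$ is within $O((J\epsilon^{e+1})^{1/(e+1)})$ of $\partial U$. Following the graph along a shortest segment to $\partial U$ leads to the frontier of the cell, which has dimension less than $j$. Replace each such cell by its frontier and repeat.
\end{proof}

\begin{lem}\label{lem:subgroups}
Given $d$, there are $C$ and a representation $V$ such that every connected $\Q$-subgroup $\bL\subset\bG$ of size $(d,H)$ has the following properties.
\begin{enumerate}
\item[(a)] It is reductive, and lies in one of finitely many $\bG(\C)$-conjugacy classes depending only on $d$.
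\item[(b)] It is the stabilizer of some $v\in V(\Z)$ with $\norm v\le H^C$.
\item[(c)] It extends to a closed reductive subgroup scheme of $\bG$ over $\Z[1/\Delta]$, for some positive integer $\Delta\le H^C$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\bG$ is anisotropic, $\bG(\Q)$ has no nontrivial unipotent elements, so $\bL$ is reductive. The $d$-tuples of polynomials of degree at most $d$ that cut out a connected reductive subgroup form a constructible set $\mc T$. There are countably many conjugacy classes of such subgroups over $\C$, and each defines a constructible subset of $\mc T(\C)$. As $\C$ is uncountable, finitely many of them cover $\mc T(\C)$. This proves (a).

The quotient $\bL\backslash\bG$ is affine, so $\bL$ is the stabilizer of a vector in some representation. By (a), there is a single representation $V_0$ in which every such $\bL$ is the pointwise stabilizer of its space of fixed vectors. This space has a basis of height $H^{O(1)}$, by (H1) and linear algebra. This gives (b), with $V$ a sum of copies of $V_0$.

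For (c), spread out the reductive group at each generic point of $\mc T$ and use Noetherian induction. This partitions $\mc T$ into finitely many strata. Each has a model over $\Z$ that carries a closed reductive subgroup scheme with the given fibers in characteristic $0$. An integral vector of height at most $H$ on a stratum is a $\Z[1/\Delta]$-point of its model, where $\Delta$ is a nonzero value of one of finitely many fixed integer polynomials.
\end{proof}

The last lemma is the spherical case of the fundamental parallelepiped inequality. It is known \cite{bc,jllm}, and we recall the standard deformation argument.

\begin{lem}\label{lem:fpp}
Let $\sigma$ be an irreducible unitary spherical representation of a split reductive group over $\Q_p$, with dominant Satake parameter $\chi$. Then $\abs{\chi(\beta^\vee)}\le p$ for every simple root $\beta$.
\end{lem}

\begin{proof}
Suppose that the set $\Theta$ of simple roots with $\abs{\chi(\beta^\vee)}>p$ is nonempty. Let $M$ be the standard Levi subgroup whose simple roots are those outside $\Theta$. Let $\zeta$ be the sum of the positive roots outside $M$, and put $\chi_s=\chi p^{s\zeta}$ for $s\ge0$.

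Since $\sigma$ is unitary, $w\chi=\bar\chi^{-1}$ for some $w$. Let $w_0$ be the longest element of the Weyl group. Then $-w_0$ fixes $\log\abs\chi$, so it preserves $\Theta$, and $w\in w_0W_M$. Hence $w\zeta=-\zeta$ and $w\chi_s=\bar\chi_s^{-1}$.

Normalize the intertwining operator $I(\chi_s)\to I(w\chi_s)$ between principal series so that it fixes the spherical vector. In the compact picture it defines invariant Hermitian forms, continuous in $s$. The quotient by the radical is the spherical representation $\sigma_s$ with parameter $\chi_s$. The operator is the composite of one attached to an element of $W_M$, which is independent of $s$, and of rank one operators attached to positive roots $\gamma$ outside $M$. The latter are invertible because $\abs{\chi_s(\gamma^\vee)}>p$ \cite{casselman}. So the radical is independent of $s$.

The form is positive definite on $\sigma_0=\sigma$. By continuity on the finite dimensional spaces of vectors fixed by compact open subgroups, it is positive definite on every $\sigma_s$. This is impossible, since the parameters of unitary spherical representations are bounded.
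\end{proof}

\end{document}
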